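# Nucleation in the two dimensional Ising system: Classical theory up to the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove the lifetime formula of classical nucleation theory for the square lattice Ising model with heat-bath dynamics, uniformly up to the critical temperature. Let $B$ be the free energy of the critical droplet in a field $h$. On a torus of side $L$, the logarithm of the lifetime is $\max\{B-2\log L,\,B/3\}$, up to an error $\varepsilon B+C_\varepsilon\log(1/h)$ for every $\varepsilon>0$. The classical exponent is therefore correct when $B\gg\log(1/h)$, and we show that it fails when $1\ll B\ll\log(1/h)$. This extends the fixed temperature theorem of Schonmann and Shlosman into the critical region. It also gives the crossover field with its exact constant, and shows that the crossover time is $L^{1+o(1)}$ rather than $L^2$.

**Keywords:** Ising model, Nucleation, Metastability, Critical region

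**PACS Numbers:** 05.50.+q

## I. Introduction

A ferromagnet in a weak field opposite to its magnetisation stays in the wrong phase for a long time. Classical nucleation theory (CNT) [1] computes this time from the free energy of one critical droplet. How close to the critical temperature $T_c$ does the computation remain correct? At what field, and after what time, does decay by one droplet give way to decay by many?

Acharyya [2] simulated the two dimensional model at one temperature. He found that the logarithm of the lifetime is linear in $1/h$. The slope in the many-droplet (coalescence) regime was about a third of the slope in the one-droplet (nucleation) regime. He also reported a crossover field $h_c\sim1/\log L$ and a crossover time $\tau_c\sim L^2$. The two regimes and the law for $h_c$ had been derived heuristically by Rikvold et al. [3].

The closest rigorous result is due to Schonmann and Shlosman [4]. At each *fixed* $T<T_c$, in infinite volume, the logarithm of the lifetime is asymptotic to a third of the barrier as $h\to0$. Gaudillière, Milanesi and Vares [5], also at fixed $T$, proved an exponential law for the transition time in domains of diameter of order $1/h$. Other results concern $T\to0$ at fixed $h$ [6]. Near $T_c$, the equilibrium droplet was studied by Cerf and Messikh [7], and the decay rate was studied non-rigorously in [8].

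The fixed temperature arguments are not uniform as $T\uparrow T_c$. Their dynamical estimates lose a constant factor per lattice spacing, whereas the barrier grows only by a constant per correlation length.

In this paper we prove the CNT formula in both regimes, uniformly up to $T_c$, and find where it stops being valid. From [4] we take the ideas of a restricted ensemble and of growing a droplet through annuli. We use the censoring inequality of Peres and Winkler [9], in the spirit of [10], and we adapt the critical mixing argument of Lubetzky and Sly [11]. The theorem of [4] is not used.

## II. Classical nucleation theory

The Gibbs weight is $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$, with $\beta>\beta_c=\frac12\log(1+\sqrt2)$ and $h>0$. All spins start at $-1$, so our signs are opposite to those of [2].

We need two exact zero-field results [12]. The spontaneous magnetisation is $m=(1-\sinh^{-4}2\beta)^{1/8}$. The free energy $\gamma(x)$ of an interface along a vector $x$, in units of $k_BT$, is the support function of the Wulff shape
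$$K=\{t\in\mathbb R^2:\ \cosh t_1+\cosh t_2\le \sinh2\beta+1/\sinh2\beta\}.$$

For a convex set $P$, let $|P|$ be its area and $\mathrm{per}(P)$ the $\gamma$-length of its boundary. Then $\mathrm{per}(K)=2|K|$, and Wulff's inequality says that $\mathrm{per}(P)^2\ge4|K||P|$.

CNT gives a droplet $P$ the free energy $\mathrm{per}(P)-2mh|P|$. The critical droplet is $K_c=K/(2mh)$, and $\rho K_c$ has free energy $Bf(\rho)$, where
$$B=\frac{|K|}{2mh},\qquad f(\rho)=2\rho-\rho^2. \tag{1}$$

Heuristically, supercritical droplets appear at rate $J\approx e^{-B}$ per site. The first one takes a time $1/(JL^2)$. If many appear and grow linearly, they fill the system when $J\tau^3\approx1$. The predicted lifetime is thus $\tau\approx e^\Phi$, with
$$\Phi=\max\{B-2\log L,\ B/3\}. \tag{2}$$

## III. Rigorous Results

Each spin receives heat-bath updates at rate one, on the $L\times L$ torus or, for $L=\infty$, on $\mathbb Z^2$. Let $m_L(t)$ be the expected spin at time $t$. The lifetime is $\tau_L=\inf\{t:m_L(t)\ge0\}$.

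Fix any $\beta_1>\beta_c$, and assume throughout that $\beta_c<\beta\le\beta_1$ and $0<h\le1/2$. As correlation length $\xi$ we take the smallest power of two that is at least $\max\{8,1/(\beta-\beta_c)\}$.

**Theorem.** *For every $\varepsilon\in(0,1)$ there is $C=C(\varepsilon,\beta_1)$ such that, if $B\ge1$ and $C\xi(B+\log(1/h))\le L\le\infty$, then*
$$m_L(t)\le-(1-\varepsilon)m\quad\text{for all } t\le h^{C}e^{(1-\varepsilon)\Phi},$$
$$m_L(t)\ge(1-\varepsilon)m\quad\text{for all } t\ge h^{-C}e^{(1+\varepsilon)\Phi}.$$

**Corollary.** *Let $\beta,h,L$ vary together.*

*(a) If $B/\log(1/h)\to\infty$ and $L/(\xi B)\to\infty$, then $\log\tau_L/\Phi\to1$. In particular, if $\beta\downarrow\beta_c$ and $h\log(1/h)\ll(\beta-\beta_c)^{15/8}$, then*
$$\log\tau_\infty=(1+o(1))\,\frac{2^{41/16}\pi}{3}\,\frac{(\beta-\beta_c)^{15/8}}{h}.$$

*(b) If $B\to\infty$ and $B/\log(1/h)\to0$, then $\log\tau_\infty/\Phi\to\infty$.*

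*(c) If $L\to\infty$, $\log\xi=o(\log L)$ and $B/\log L\to\alpha\in(0,\infty)$, then $\log\tau_L/\log L\to\max\{\alpha-2,\alpha/3\}$. The two regimes meet at $\alpha=3$, that is, at*
$$h_c=(1+o(1))\frac{|K|}{6m\log L},\qquad \tau_c=L^{1+o(1)}.$$

Parts A and B contain equilibrium estimates. Part C bounds the lifetime from below, parts D and E bound it from above, and part F concludes.

### A. Notation and zero-field estimates

Constants $c,C>0$ depend only on $\beta_1$ unless indicated, and $\asymp$ means equality up to such constants. The exact formulas give
$$\gamma(x)\asymp|x|/\xi,\qquad m\asymp\xi^{-1/8},\qquad hm\xi^2\asymp1/B,\qquad \operatorname{diam}K_c\asymp D:=\xi B.$$

In parts A–E we work along an arbitrary sequence of parameters with $B/\log(1/h)\to\infty$. Then $\log D=o(B)$ and $m=e^{-o(B)}$. Multiplying $h$ by a fixed number in $(0,1)$ preserves this regime.

Radii and tolerances such as $a,\rho,A,\delta,\eta,\varepsilon$ are fixed along the sequence, and $O(\cdot)$, $o(\cdot)$ may depend on them. *Exponentially small* means at most $e^{-\theta B}$ for some $\theta>0$ depending on them. Our local constructions have diameter $O(D)$, and we take $L/D$ large enough for them to fit in the torus.

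Write $\Lambda_n=\{-n,\dots,n\}^2$ and $M_S=\sum_{x\in S}\sigma_x$. The Gibbs measure in $V$ with field $g$ and boundary spins $\pm$ is $\mu^\pm_{V,g}$. In infinite volume, $\mu^\pm$ are the zero-field phases, $\mu_h$ is the state in field $h$, and $\phi$ is the zero-field random-cluster (FK) measure. Put $b_n=\mu^+_{\Lambda_n,0}(\sigma_0)$.

A *block* is a $\xi\times\xi$ square of the grid $\xi\mathbb Z^2$. Let $W_\rho$ be the union of the blocks contained in $\rho K_c$, so that $2hm|W_\rho|=\rho^2B+o(B)$. A circuit in an annulus always surrounds its hole.

We use the FKG, Griffiths and GHS inequalities, and the Edwards–Sokal coupling and planar duality [13]. We also use the following results.

**(T1)** In a rectangle with sides $O(\xi)$ and bounded aspect ratio, FK crossing probabilities are bounded away from 0 and 1, uniformly in the boundary condition [14, Theorem 1.3]. At $\beta_c$, and hence above it, an open path joins $\Lambda_n$ to $\partial\Lambda_N$ with probability at least $c(n/N)^{1/8}$ [15].

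**(T2)** In a finite ferromagnet with arbitrary fields and boundary spins, the covariance of two spins is at most their correlation with zero field and free boundary [16, Corollary 1.3]. It is therefore at most $\mu^+(\sigma_x\sigma_y)$.

**(T3)** The two-point function $G$ at the dual temperature has decay rate $\gamma$, and $G(x)\le e^{-\gamma(x)}$. In a box with minus boundary and zero field, the probability that a contour visits distinct dual sites $y_1,\dots,y_N$ in cyclic order is at most $\exp(-\sum_i\gamma(y_{i+1}-y_i))$, where $y_{N+1}=y_1$ [17].

**(T4)** (Simon–Lieb [18].) Let $G_s$ be the dual two-point function in $\Lambda_s$ with free boundary. Then $G(z)\le\sum_{|y|_\infty=s}G_s(y)G(z-y)$ for $z\notin\Lambda_s$. Likewise, the dual magnetisation at $0$, with plus spins outside $\Lambda_s$, is at most $\sum_{|y|_\infty=s}G_s(y)$.

**(T5)** (Censoring [9, 10].) A *schedule* prescribes in advance which sites may be updated during each of finitely many time intervals. Suppose that, in a finite volume, the initial law has a decreasing density with respect to the Gibbs measure. Then the law produced by a schedule is stochastically below the law produced by the full dynamics in the same time.

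**Lemma 1.** *Let $O_n$ be the event that $\Lambda_n\setminus\Lambda_{n/2}$ contains an open circuit connected to infinity.*

*(a) $\phi(O_n^c)\le Ce^{-cn/\xi}$.*

*(b) For $0<a<a'$, the zero-field FK probability that $W_{a'}\setminus W_a$ contains no open circuit is exponentially small, whatever the edges outside this annulus. So is the $\mu^+$-probability that it contains no plus circuit.*

*(c) $0\le b_n-m\le C(n+1)^{-1/8}e^{-cn/\xi}$.*

*Proof.* (a) For $|x|_\infty\ge5\xi$, let $q(x)$ be the probability of a dual path from $\Lambda_\xi$ to $x+\Lambda_\xi$. Join $k$ translates of this event by dual circuits in the annuli $jx+(\Lambda_{2\xi}\setminus\Lambda_\xi)$. By (T1), FKG and (T3),
$$(cq(x))^k\le C\xi^4e^{-k\gamma(x)}.$$
Letting $k\to\infty$ gives $q(x)\le Ce^{-\gamma(x)}$.

We may assume that $n/\xi$ is large. If $O_n$ fails, a dual path crosses $\Lambda_n\setminus\Lambda_{n/2}$ or surrounds $\Lambda_{n/2}$. Then for some $r=2^jn$, $j\ge0$, two blocks meeting $\Lambda_r$ and at distance at least $cr$ are dually connected. Sum over $j$ and over the $O((r/\xi)^4)$ pairs of blocks.

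(b) By (T3) and (T4), a given dual site is dually connected to distance $n$ with probability at most $Cne^{-cn/\xi}$, under any boundary condition. Take $n$ of order $D$ and sum over the sites in the middle of the annulus. This proves the first claim. By (a), the circuit is also connected to infinity, and hence plus under $\mu^+$, outside an exponentially small event.

(c) Conditioning on the outermost open circuit gives $m\ge b_n\phi(O_n)$. Choose a constant $\lambda$ with $\phi(O_{\lambda\xi})\ge1/2$. For $8\le n\le\lambda\xi$, intersect $O_{\lambda\xi}$ with an open circuit in $\Lambda_n\setminus\Lambda_{n/2}$ and an open path from $\Lambda_{n/2}$ to $\partial\Lambda_{\lambda\xi}$. By (T1) and FKG, $\phi(O_n)\ge c(n/\xi)^{1/8}$, so $b_n\le Cn^{-1/8}$. For larger $n$, use $b_n-m\le b_\xi\,\phi(O_n^c)$. ∎

We draw four consequences. Conditioning outside two disjoint boxes gives $\mu^+(\sigma_0\sigma_y)\le b_n^2$ with $n=\lfloor|y|_\infty/2\rfloor-1$. By (c), the susceptibility of $\mu^+$ satisfies
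$$\chi\le Cm^2\xi^2. \tag{3}$$
Hence $\sum_{y\in\Lambda_n}\mu^+(\sigma_0\sigma_y)\le Cm^2n^2$ for $n\ge\xi$. Integrating (T2) in the field gives
$$\mu^\pm_{\Lambda_{k\xi},h}(\sigma_0)\le\pm b_{k\xi}+Cmk^2/B\qquad(k\ge1). \tag{4}$$
By GHS and (3), for $0\le g=O(h)$ and $|S|=O(D^2)$,
$$\log\mu^+(e^{gM_S})\le gm|S|+\tfrac12g^2\chi|S|=gm|S|+O(1). \tag{5}$$
Finally, let $Q$ have diameter $O(D)$ and meet each row and column in an interval. It has $O(D)$ sites at each distance from its complement, so (c) gives
$$h\sum_{x\in Q}|\mu^-_{Q,0}(\sigma_x)+m|=O(hDm\xi)=O(1). \tag{6}$$

### B. Droplets in equilibrium

For $Q$ as in (6), write $\mu^-_{Q,h}(E)=\mu^-_{Q,0}(e^{hM_Q};E)/\mu^-_{Q,0}(e^{hM_Q})$. Apply Hölder's inequality and (5) to the numerator, and Jensen's inequality and (6) to the denominator. For every event $E$ and fixed $\eta\in(0,1)$ we get
$$\mu^-_{Q,h}(E)\le\mu^-_{Q,0}(E)^{1-\eta}\,e^{2hm|Q|+O(1)}. \tag{7}$$

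Let $\mathcal C_x$ be the nearest-neighbour plus cluster of $x$. Its *radius* is $\rho(\mathcal C_x)=\mathrm{per}(\operatorname{conv}\mathcal C_x)/(2B)$, with $\rho(\emptyset)=0$. Clusters winding around the torus have infinite radius. Let $R$ be the decreasing event that all radii are at most 1. For a finite subset $V$ of the lattice or the torus, the restricted ensemble is $\nu_V=\mu^-_{V,h}(\cdot\mid R)$.

To *explore from outside $Q$* means to reveal the spins off $Q$, the plus clusters that leave $Q$, and their outer boundaries. The unrevealed set $V'\subset Q$ has minus boundary. Its conditional law is $\mu^-_{V',h}$ if we started from $\mu^-_{V,h}$, and $\nu_{V'}$ if we started from $\nu_V$. By FKG, both are dominated by $\mu^-_{Q,h}$.

**Lemma 2.** *Let $\nu$ be $\mu^-_{V,h}$ or $\nu_V$. Uniformly in $V$, $x$ and $0\le a\le a'\le A$,*
$$\nu\big(a\le\rho(\mathcal C_x)\le a'\big)\le\exp\big(-B\min\{f(a),f(a')\}+o(B)\big).$$

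*Proof.* The case $a=0$ is trivial. Lay a grid of mesh $\eta D$ around $x$, and let $P$ be the convex hull of the grid squares meeting $\mathcal C_x$. There are $O(1)$ possibilities for $P$. The number $\rho_P=\mathrm{per}(P)/(2B)$ exceeds $\rho(\mathcal C_x)$ by at most $C\eta$.

Fix $P$ and explore from outside $Q=P\cap\mathbb Z^2$. The probability that $P$ occurs is then at most $\mu^-_{Q,h}(E)$, where $E$ is the increasing event $\{\rho(\mathcal C_x)\ge\rho_P-C\eta\}$.

To bound $\mu^-_{Q,0}(E)$, enlarge $Q$ to a box of side $O(D)$. On $E$, a contour surrounds $\mathcal C_x$. Choose one of its sites in each grid square that it visits, and join these sites in the order of the contour. A closed polygon is at least as long as the boundary of its convex hull. So this polygon has $\gamma$-length at least $2B(\rho_P-C\eta)$, with a larger $C$. There are $D^{O(1)}$ such polygons, and (T3) gives
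$$\mu^-_{Q,0}(E)\le e^{-2B(\rho_P-C\eta)+o(B)}.$$

Wulff's inequality gives $2hm|Q|\le B\rho_P^2+o(B)$. By (7), $\mu^-_{Q,h}(E)\le\exp(-Bf(\rho_P)+C_A\eta B+o(B))$. The claim follows because $f$ is concave and $\eta$ is arbitrary. ∎

**Lemma 3.** *Uniformly in $V$ and $x\in V$, we have $\nu_V(\sigma_x)\le-m+o(m)$.*

*Proof.* Take $x=0$. Let $H_k$ be the event that a plus path joins $\Lambda_{\xi+1}\setminus\Lambda_\xi$ to the complement of $\Lambda_{k\xi}$. It depends only on spins outside $\Lambda_\xi$. For $k\ge4$, the circuit in $O_{k\xi}$ blocks such a path under $\mu^-$.

Explore from outside $\Lambda_{2k\xi}$, and use (7) with $\eta=1/2$ and Lemma 1(a). For $4\le k\le B$ this gives
$$\nu_V(H_k\setminus H_{2k})\le\mu^-_{\Lambda_{2k\xi},h}(H_k)\le Ce^{-ck+Ck^2/B}.$$
For a small constant $\delta$ and $k\le\delta B$, the right side is at most $Ce^{-ck/2}$. For $k\ge\delta B/2$, Lemma 2 shows that $\nu_V(H_k)$ is exponentially small. Summing dyadically, $\nu_V(H_k)=o(1)$ for $k=\lceil B^{1/4}\rceil$.

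With this $k$, explore from outside $\Lambda_{k\xi}$. This decides $H_k$. On $H_k^c$ the origin is unrevealed, and its conditional mean is at most $-m+Cmk^2/B$ by (4).

To treat $H_k$, condition instead on the spins outside $\Lambda_\xi$. By FKG and (4), the conditional mean is at most $\mu^+_{\Lambda_\xi,h}(\sigma_0)\le Cm$. So $H_k$ contributes at most $o(m)$. ∎

Put $\pi_\rho=\mu^-_{W_\rho,h}$ and $f_+=\max\{f,0\}$. Let $E(a,\rho)$ be the event that $W_\rho\setminus W_a$ contains a plus circuit.

**Lemma 4.** *For $0<a<\rho$ and $0\le g\le h$,*
$$\mu^-_{W_\rho,0}\big(e^{gM_{W_\rho}};E(a,\rho)\big)\ge\exp\big(gm|W_\rho|-2\rho B-o(B)\big), \tag{8}$$
$$\pi_\rho(E(a,\rho))\ge\exp\big(-Bf_+(\rho)-o(B)\big). \tag{9}$$

*Proof. Step 1: dual paths.* We use a convex hull argument in the spirit of Alexander [19]. Let $s=\lceil\xi\sqrt{B\log D}\,\rceil$, so that $\xi\log D\ll s\ll D$. Let $y$ range over the $8s$ sites with $|y|_\infty=s$.

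For every $t\in\partial K$ we have $\sum_yG_s(y)e^{t\cdot y}\ge1$. Otherwise the sum would be less than 1 at some $t'\notin K$, and by symmetry also at $0$. Iterating (T4) would then make $G(z)e^{t'\cdot z}$ bounded in $z$. This contradicts the fact that the decay rate is the support function of $K$.

Put $\kappa(y)=-\log(8sG_s(y))$, which is at least $cs/\xi$ by (T3). For every $t\in\partial K$, some $y$ has $t\cdot y\ge\kappa(y)$. Comparing support functions, the convex hull of the points $y/\kappa(y)$ contains the unit ball of $\gamma$. Every vector $v$ can therefore be written as
$$v=\lambda y+\lambda'y',\qquad\lambda,\lambda'\ge0,\qquad\lambda\kappa(y)+\lambda'\kappa(y')\le\gamma(v).$$

Interleave $\lfloor\lambda\rfloor$ steps $y$ and $\lfloor\lambda'\rfloor$ steps $y'$ in proportion. This walk has at most $C|v|/s$ steps, stays within $Cs$ of the segment $[0,v]$, and ends within $Cs$ of $v$. Under any boundary condition, a step $y$ is realised by a dual path inside its own box with probability at least $G_s(y)$. For $|v|=O(D)$, FKG shows that all steps are realised with probability at least
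$$e^{-\gamma(v)}(8s)^{-C|v|/s}=e^{-\gamma(v)-o(B)}.$$

*Step 2: proof of (8).* Fix $a<a'<a''<\rho$. Choose a convex polygonal curve strictly between the boundaries of $a''K_c$ and $\rho K_c$. It can be taken with $O(1)$ sides, whose lengths and distances from both boundaries are of order $D$. Its $\gamma$-length is at most $2\rho B$.

Apply Step 1 to each side. Join successive paths by dual circuits of size $Cs$ around the vertices. By (T1) and FKG, each circuit has probability at least $e^{-Cs/\xi}=e^{-o(B)}$. Thus a dual circuit surrounds $W_{a''}$ with probability at least $e^{-2\rho B-o(B)}$.

Given this, Lemma 1(b) provides an open circuit in $W_{a''}\setminus W_{a'}$ with probability $1-o(1)$. It is cut off from the boundary, so it is plus with probability $1/2$. Hence $\mu^-_{W_\rho,0}(E(a',\rho))\ge e^{-2\rho B-o(B)}$.

Given $E(a',\rho)$, each spin of $W_{a'}$ has mean at least $m$. By FKG, the other spins have at least their unconditional means, which are controlled by (6). Apply Jensen's inequality and let $a'\uparrow\rho$ to get (8).

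*Step 3: proof of (9).* Let $\psi(g)=\log\mu^-_{W_\rho,0}(e^{gM_{W_\rho}})+gm|W_\rho|$. This function is convex and $\psi(0)=0$. Put $g_0=h\min\{1,(2-\eta)/\rho\}$.

The set $W_\rho$ lies in $2-\eta$ times the critical droplet of the field $g_0$. By Lemma 2 at that field, the corresponding event $R$ fails with exponentially small probability. Lemma 3 then gives $\psi'(g_0)\le o(m)|W_\rho|$. Also $\psi'(h)\le(2m+h\chi)|W_\rho|$ by GHS, and $h\chi=o(m)$.

Integrating and letting $\eta\downarrow0$, we get $\psi(h)\le B\max\{0,-f(\rho)\}+o(B)$. By (8), $\pi_\rho(E(a,\rho))\ge\exp(-Bf(\rho)-\psi(h)-o(B))$. This proves (9). ∎

### C. The lower bound on the lifetime

Since $f(a)\ge a$ on $[0,1]$, Lemma 2 gives $\nu_V(e^{B\rho(\mathcal C_x)})\le e^{o(B)}$, uniformly in $V$ and $x$.

Suppose that $\sigma\in R$ and that turning $\sigma_x$ to plus leaves $R$. The perimeter of the convex hull is subadditive for intersecting sets. So the distinct clusters adjacent to $x$, of which there are at most four, have total radius at least $1-o(1)$.

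Reveal these clusters one at a time. After each, the unrevealed spins again have a law $\nu_{V'}$. The exponential moment bounds therefore multiply. By Markov's inequality, the event just described has $\nu_V$-probability at most $e^{-B+o(B)}$.

Let $X$ be the dynamics in $V$ with minus boundary, started from all minus. Let $Y$ start from $\nu_V$ and use the same clocks and random numbers, but reject updates that leave $R$. Then $Y$ is stationary, and $X\le Y$ until the first rejection. The expected number of rejections by time $t$ is at most $t|V|e^{-B+o(B)}$. By Lemma 3,
$$\mathbb E X_t(0)\le-m+o(m)+2t|V|e^{-B+o(B)}.$$

For $t\le e^{B-2\log L-\varepsilon B}$, take $V$ to be the torus. For $t\le e^{B/3-\varepsilon B}$, put $n=\lceil e^{B/3}\rceil$. Take $V$ to be the torus if $L\le2n+3$, and $V=\Lambda_n$ otherwise.

In the last case, $X_t(0)$ can differ from the true spin only if $n$ clocks ring in order along a self-avoiding path ending at $0$. This has probability at most
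$$4^nt^n/n!\le(4et/n)^n. \tag{10}$$
In every case the error terms are $o(m)$. Therefore
$$m_L(t)\le-m+o(m)\qquad\text{for all }t\le e^{\Phi-\varepsilon B}. \tag{11}$$

### D. Relaxation in regions of small area

**Lemma 5.** *In a union $S$ of $n$ blocks, with field $h$ and any boundary spins, the inverse spectral gap is at most $\xi^Ce^{C\sqrt n}$.*

*Proof.* Let $8\le r\le\xi$ be a power of two. Let $T(n,r)$ be the largest inverse gap over unions of at most $n$ squares of the grid $r\mathbb Z^2$, and over boundary spins.

*Cutting.* Suppose $S$ has $n$ such squares. Call a row or column of squares *central* if at most $7n/8$ squares of $S$ lie strictly on each side of it. At least $n/2$ squares lie in both a central row and a central column. So in one direction there are at least $\sqrt{n/2}$ central lines, and one of them contains $k\le\sqrt{2n}$ squares of $S$.

Say this line is a column. It splits $S$ into left, middle and right parts $S_1,S_2,S_3$. For $n$ above a constant $n_0$, both $S_1\cup S_2$ and $S_2\cup S_3$ have at most $0.9n$ squares.

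*Coupling.* Take any two configurations on $S_1$. Following [11], we couple the resulting Gibbs measures on $S_2\cup S_3$ so that they agree on $S_3$ with probability at least $c^k$.

Represent the field by a plus ghost site. Let $\phi^w$ be the FK measure with the boundary and the ghost wired together. The FK representation of either Gibbs measure is $\phi^w$ conditioned on a decreasing event, namely that opposite fixed spins are not connected.

Explore, edge by edge, the set $\mathcal C$ of sites of $S_2\cup S_3$ joined to $S_1$ by open lattice paths inside $S$ in a sample of $\phi^w$. Reveal the same edges in the two conditioned samples, using common uniform variables. By FKG, both stay below the first sample.

At the end, all edges from $S_1\cup\mathcal C$ to the rest of $S$ are closed in all three samples. The spins in the rest of $S$ then have the same conditional law in the two conditioned samples, and we take them equal. The coupling succeeds if $\mathcal C$ misses $S_3$.

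For this it is enough that each vertical run of squares of $S_2$ has a dual crossing from top to bottom. These crossings are implied by $O(k)$ dual crossing events $F$ of $r\times r$ and $r\times2r$ rectangles. For each $F$, the worst case is that the boundary of its rectangle is wired to the ghost.

Let $\mathbb P_0$ be the zero-field Edwards–Sokal measure of that rectangle with plus boundary, and $M$ its total spin. By Cauchy–Schwarz, (T1) and (T2),
$$\phi^w(F)\ge\frac{\mathbb E_0(e^{hM};F)}{\mathbb E_0e^{hM}}\ge\frac{\mathbb P_0(F)^2}{\mathbb E_0e^{hM}\,\mathbb E_0e^{-hM}}\ge c\,e^{-Ch^2m^2\xi^4}.$$
The right side is bounded below, since $hm\xi^2\asymp1/B$. FKG now gives the success probability $c^k$.

*Recursion.* Resampling $S_2\cup S_3$ and then $S_1\cup S_2$ couples any two configurations with probability at least $c^k$. So the dynamics that resamples these two sets has inverse gap at most $Cc^{-k}$. The single-site inverse gap is at most twice this number times the worst inverse gap in either set [20, Proposition 3.4].

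Thus $T(n,r)\le e^{C\sqrt n}\,T(0.9n,r)$ for $n>n_0$. Iteration gives $T(n,r)\le e^{C\sqrt n}\,T(n_0,r)$. For $r\ge16$ it follows that
$$T(n_0,r)\le T(4n_0,r/2)\le C\,T(n_0,r/2).$$
Since $T(n_0,8)\le C$, we get $T(n_0,\xi)\le\xi^C$. ∎

Every configuration of $S$ has Gibbs probability at least $e^{-C|S|}$. Hence, after a time $C|S|\xi^Ce^{C\sqrt n}$, the law of the dynamics in $S$ is pointwise at least half the Gibbs measure, from any start.

### E. The upper bound on the lifetime

Measures on a subset of sites are extended by minus spins. Write $\nu\succeq p\nu'$ if $\nu(F)\ge p\,\nu'(F)$ for all increasing $F\ge0$. Equivalently, $\nu$ stochastically dominates $p\nu'+(1-p)\delta_-$, where $\delta_-$ is the point mass on all minus. Every schedule preserves this relation.

Put $\bar f(\rho)=f(\min\{\rho,1\})$. We first estimate the cost of advancing a droplet across one annulus.

**Lemma 6.** *Let $0\le a<a'$ and $\delta>0$, with $\delta<a$ if $a>0$. Put $\rho=a'+\delta$ and $u=\pi_\rho(E(a',\rho)\mid\sigma_{W_a})$. Then $u$ is increasing, and*
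$$\mu_h\big(u\le e^{-B(\bar f(a')-\bar f(a)+5\delta)}\big)$$
*is exponentially small.*

*Proof.* Monotonicity follows from FKG. For $a=0$, $u$ is constant and (9) applies.

Let $a>0$, and write $E'=E(a',\rho)$ and $E''=E(a-\delta,a)$. Under $\pi_\rho$, the event $E''$ requires a cluster with radius in $[a-\delta-o(1),\rho]$. By Lemma 2 and the trivial bound 1,
$$\pi_\rho(E'')\le\exp\big(-B\min\{f_+(a-\delta),f_+(\rho)\}+o(B)\big).$$
For $r\le\rho$ we have $\max\{f_+(\rho)-f_+(r),0\}\le\bar f(\rho)-\bar f(r)$. Also, $\bar f$ is 2-Lipschitz. With (9), this gives
$$\pi_\rho(E'')/\pi_\rho(E')\le\exp\big(B(\bar f(a')-\bar f(a)+4\delta)+o(B)\big).$$

Let $\lambda$ be the threshold in the statement, and let $\nu=\pi_\rho(\cdot\mid E')$. Since $E''$ depends only on $W_a$,
$$\nu(u\le\lambda,\,E'')=\frac{\pi_\rho(u;\,u\le\lambda,\,E'')}{\pi_\rho(E')}\le\frac{\lambda\,\pi_\rho(E'')}{\pi_\rho(E')}\le e^{-\delta B+o(B)}.$$

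On $W_{a'}$, the measure $\nu$ lies stochastically between $\mu_h$ and $\mu^+_{W_{a'},h}$. By GHS, the means of a spin under these last two measures differ by no more than at zero field. Monotone coupling and Lemma 1(c) show that $\nu$ and $\mu_h$ are exponentially close in total variation on $W_a$. Finally, $E''$ fails with exponentially small $\mu_h$-probability, by Lemma 1(b). ∎

**Lemma 7 (a sweep).** *Let $a\in\{0,1\}$, $A>1$ and $\varepsilon>0$. There are a schedule in $W_{A+1}$, of duration at most $e^{\varepsilon B}$ and with transition kernel $\mathsf P$, and an increasing function $p\ge0$ of $\sigma_{W_a}$, such that*
$$\mathsf PF(\sigma)\ge p(\sigma)\,\mu_h(F\mid\sigma_{W_a})$$
*for all increasing $F\ge0$ depending on $W_A$. Moreover, $\mu_h(p<e^{-(1-a+\varepsilon)B})$ is exponentially small.*

*Proof.* Take radii $a=a_0<\dots<a_J=A$ with equal spacing $w<1$, and $\delta<w$. At step $j$, update only $W_{a_j+\delta}\setminus W_{a_{j-1}}$, for the time given after Lemma 5.

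This annulus has at most $CAwB^2$ blocks. So the total duration is at most $\exp(C\sqrt{Aw}\,B+o(B))$. Choose $w$ to make this at most $e^{\varepsilon B}$, and then choose $\delta$ with $5J\delta\le\varepsilon/2$.

Let $\mathsf P_j$ be the kernel of step $j$, and $u_j$ the function of Lemma 6 for $(a_{j-1},a_j)$. If $F\ge0$ is increasing and depends on $W_{a_j}$, then
$$\mathsf P_jF\ge\tfrac12\,\pi_{a_j+\delta}(F\mid\sigma_{W_{a_{j-1}}})\ge\tfrac12\,u_j\,\mu_h(F\mid\sigma_{W_{a_{j-1}}}).$$
The first inequality lowers the outer boundary spins to minus. The second restricts to $E(a_j,a_j+\delta)$ and conditions on the outermost plus circuit.

The right side is nonnegative, increasing and depends only on $W_{a_{j-1}}$, so we can iterate:
$$\mathsf P_1\cdots\mathsf P_JF\ge2^{-J}\mu_h(u_1\cdots u_JF\mid\sigma_{W_a}).$$
By FKG, we may take $p=2^{-J}\mu_h(u_1\cdots u_J\mid\sigma_{W_a})$.

The exponents in Lemma 6 add up to $1-a+5J\delta$. By Markov's inequality, outside an exponentially small set of $\sigma_{W_a}$, all the $u_j$ exceed their thresholds with conditional probability at least $1/2$. This gives the bound on $p$. ∎

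A sweep may succeed only rarely. To repeat it, we need a stationary state that almost always offers a place to start.

**Lemma 8.** *Let $\mathcal S$ be an increasing event depending on $W_1$, with $\mu_h(\mathcal S^c)\le e^{-\theta B}$ for a fixed $\theta>0$. For every sufficiently large fixed $A$, there is a set $Z\subset W_A\cap\xi\mathbb Z^2$ of $O(1)$ points such that*
$$\pi_A(\text{no translate }\mathcal S+z,\ z\in Z,\text{ occurs})\le e^{-3B}.$$

*Proof.* Choose $n\asymp A^2$ points $z$ such that the sets $z+W_3$ are disjoint and lie in $W_A$. Let $N$ count the annuli $z+(W_2\setminus W_1)$ that contain a plus circuit. The event $N\le n/3$ is decreasing, so it suffices to bound its probability at the smaller field $g=h/4$.

On this event there is a set $I$ of at least $n/3$ annuli for which one of two events $H$ occurs.

*First case: no annulus of $I$ contains a circuit of constant sign.* Open circuits have constant sign. So Lemma 1(b) gives $\mu^-_{W_A,0}(H)\le e^{-cB|I|}$. By Cauchy–Schwarz and (5),
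$$\mu^-_{W_A,0}(e^{gM_{W_A}};H)\le\exp\big(gm|W_A|-cBn+O(1)\big). \tag{12}$$

*Second case: every annulus of $I$ contains a minus circuit.* The set $W_2$ lies in the critical droplet of the field $2g$. By Lemma 3, all its spins have negative mean under $\mu^-_{W_2,2g}$. Monotonicity in the fields gives $\mu^-_{W_2,0}(e^{2gM_{W_1}})\le1$.

Let $U$ be the union of the holes $z+W_1$ of the annuli in $I$. Conditioning on the outermost minus circuits gives $\mu^-_{W_A,0}(e^{2gM_U};H)\le1$. Apply Cauchy–Schwarz, and use (5) on $W_A\setminus U$. Since $gm|U|\ge cBn$, we again get (12).

Divide (12) by the lower bound (8), and sum over $I$ and both cases:
$$\pi_A(N\le n/3)\le2^{n+1}\exp(-cBn+2AB+o(B)).$$
Here $c$ does not depend on $A$.

Now work under $\pi_A$. Given the outermost plus circuits in a set of annuli, the laws in their holes are independent and dominate $\mu_h$. So the probability that $N>n/3$ and no $\mathcal S+z$ occurs is at most $2^ne^{-\theta Bn/3}$. Both bounds are below $e^{-4B}$ for large $A$. ∎

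Let $\pi_A^x$ be the translate of $\pi_A$ by $x$, and $P_t$ the semigroup of the full dynamics. For the kernel $\mathsf P$ of any schedule, including $P_t$,
$$\pi_A^x\,\mathsf P\succeq\pi_A^x. \tag{13}$$
Indeed, holding the spins outside $x+W_A$ at minus lowers the process and makes $\pi_A^x$ stationary.

**Lemma 9 (growth).** *Let $0<\varepsilon<1/4$ and let $A$ be sufficiently large. If $x,y\in\xi\mathbb Z^2$ and $|x-y|=O(D)$, then*
$$\pi_A^xP_T\succeq(1-e^{-B})\,\pi_A^y\qquad\text{for }T=e^{5\varepsilon B}.$$

*Proof.* If $L=\infty$, first lower the dynamics to that of a large finite box with minus boundary.

Apply Lemma 7 from radius 1 to radius 7, and let $\mathcal S=\{p\ge e^{-\varepsilon B}\}$. This event does not depend on $A$, so Lemma 8 applies for large $A$.

The annulus $W_7\setminus W_1$ contains a translate $z_0+W_2$, with $z_0\in\xi\mathbb Z^2$. From any $\sigma\in\mathcal S$, the sweep therefore produces a law $\succeq e^{-\varepsilon B}\pi_2^{z_0}$. By (9) and $f(2)=0$, we have $\pi_2\succeq e^{-o(B)}\mu_h|_{W_1}$.

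Follow this with a second sweep, centred at $z_0$, from radius 1 to any fixed radius $A'$. Average Lemma 7 over $\mu_h|_{W_1}$ and use FKG. Together, the two sweeps take any $\sigma\in\mathcal S$ to a law $\succeq e^{-3\varepsilon B}\mu_h|_{z_0+W_{A'}}$.

A *trial* chooses $z\in Z$ uniformly and runs the two sweeps translated by $x+z$. Take $A'$ so large that the second sweep always covers $y+W_A$. Let $\mathsf Q$ be the kernel of a trial, and $\mathcal S^*=\bigcup_{z\in Z}(\mathcal S+x+z)$. Then
$$\mathsf Q(\sigma,\cdot)\succeq q\,\pi_A^y\quad\text{for }\sigma\in\mathcal S^*,\qquad q=e^{-3\varepsilon B}/|Z|.$$

By Strassen's theorem, a trial started in $\mathcal S^*$ can be coupled with a coin of success probability $q$, so that given success its outcome dominates $\pi_A^y$. By (13), this domination survives all later trials.

Run $k=\lceil2B/q\rceil$ trials from $\pi_A^x$. By (13) and Lemma 8, each starts outside $\mathcal S^*$ with probability at most $e^{-3B}$. So the probability of no success is at most $(1-q)^k+ke^{-3B}\le e^{-B}$. Decomposing according to the first success gives $\pi_A^x\mathsf Q^k\succeq(1-e^{-B})\pi_A^y$.

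The trials take a time at most $2ke^{\varepsilon B}\le T$. Given the choices of $z$, they form a schedule. The density of $\pi_A^x$ with respect to the Gibbs measure is proportional to the indicator that all spins off $x+W_A$ are minus, which is decreasing. Apply (T5), and use (13) for the remaining time. ∎

We now combine nucleation and growth. Fix $A\ge5/\varepsilon$ as in Lemma 9. Let $\ell=O(D)$ be a multiple of $\xi$ such that $W_{A+1}$ fits in a square of side $\ell-2$. Put $n=\min\{\lfloor L/\ell\rfloor,\lceil e^{B/3}\rceil\}$. The dynamics dominates independent dynamics, with minus boundaries, in the $n^2$ cells $x+W_{A+1}$, $x\in\ell\{0,\dots,n-1\}^2$.

By Lemma 7 with $a=0$, (T5) and (13), the law in a cell at time $e^{\varepsilon B}$ is $\succeq p\,\pi_A^x$, where $p=e^{-(1+\varepsilon)B}$. By (13) and induction, the law at time $ke^{\varepsilon B}$ is $\succeq(1-(1-p)^k)\pi_A^x$.

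Take $k=\lceil B/(pn^2)\rceil$. Since $e^B/n^2\le4\ell^2e^\Phi$, the elapsed time is at most $e^{\Phi+3\varepsilon B}$. By independence of the cells, the law of the whole system is then $\succeq(1-e^{-B})\nu$, for some mixture $\nu$ of the measures $\pi_A^x$.

For each $x$ separately, at most $2n$ applications of Lemma 9 carry $\pi_A^x$ to $\pi_A$. By (13), the law at every time $t\ge e^{\Phi+7\varepsilon B}$ is therefore $\succeq(1-e^{-B/2})\pi_A$.

By convexity in the field and (8),
$$h\,\pi_A(M_{W_A})\ge\log\mu^-_{W_A,0}(e^{hM_{W_A}})\ge hm|W_A|\,(1-4/A-o(1)).$$
So some site has $\pi_A$-mean at least $(1-4/A-o(1))m$. The true dynamics is translation invariant, and $e^{-B/2}=o(m)$. Hence, far enough along the sequence,
$$m_L(t)\ge(1-\varepsilon)m\qquad\text{for all }t\ge e^{\Phi+7\varepsilon B}. \tag{14}$$

### F. Proofs of the Theorem and the Corollary

The sequence of parameters was arbitrary, and $\Phi\ge B/3$. Apply (11) and (14) with $\varepsilon/21$ in place of $\varepsilon$. We get $C_0=C_0(\varepsilon,\beta_1)$ such that both assertions of the Theorem hold, without the powers of $h$, whenever $B\ge C_0\log(1/h)$ and $L\ge C_0\xi B$.

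It remains to treat $1\le B<C_0\log(1/h)$. For large $C$ we then have $h^Ce^\Phi\le\varepsilon/2$. The first assertion follows from $m_L(t)\le-1+2t$.

For the second, choose $h'<h$ whose barrier is $B'=C_1\log(1/h)$, with $C_1\ge C_0$. Since $B\ge1$, we have $\log(1/h')\le\log(1/h)+\log B'$. This is at most $B'/C_0$ if $C_1$ is large. The case already proved applies at $h'$, and gives magnetisation at least $(1-\varepsilon)m$ for $t\ge e^{2B'}=h^{-2C_1}$. Since $m_L(t)$ increases with the field, the Theorem follows. ∎

Parts (a) and (c) of the Corollary follow from the Theorem. For the constant in (a), note that as $\beta\downarrow\beta_c$ the shape $K$ is asymptotically a disc of radius $4(\beta-\beta_c)$, while $m\sim2^{7/16}(\beta-\beta_c)^{1/8}$.

In (b), the relation $B\asymp\xi^{-15/8}/h$ gives $\log\xi\asymp\log(1/h)\gg B$. Compare the dynamics with that in $\Lambda_\xi$ with minus boundary. The bounds (4) and (10) did not use $B\gg\log(1/h)$, and they give
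$$m_\infty(t)\le-m+Cm/B+2(4et/\xi)^\xi.$$
For large $B$ and $\xi$, this is negative when $t\le\xi/(8e)$. Hence $\log\tau_\infty\ge\log\xi-C\gg\Phi$. ∎

## IV. Summary

For the two dimensional Ising model with heat-bath dynamics, CNT gives the correct logarithm of the lifetime in both the nucleation and the coalescence regime, uniformly up to $T_c$. In the critical region the formula holds for $h\log(1/h)\ll(\beta-\beta_c)^{15/8}$. It fails when the barrier is large but much smaller than $\log(1/h)$, because critical slowing down then dominates.

The crossover field is asymptotic to $|K|/(6m\log L)$. The crossover time is $L^{1+o(1)}$, so the quadratic law fitted on small lattices in [2] is not the asymptotic one.

The lifetime here is defined through the mean magnetisation, whereas [2] measured a median first-passage time. We have not determined the prefactor of the lifetime, and our constants are not uniform as $T\to0$.
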